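\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\def\bba{\mathbb A}
\def\ocal{\mathcal O}
\def\hcal{\mathcal H}
\def\kcal{\mathcal K}
\def\vcal{\mathcal V}
\def\pcal{\mathcal P}
\def\ycal{\mathcal Y}
\def\pfr{\mathfrak p}
\def\vare{\varepsilon}
\def\La{\Lambda}

\begin{document}
\title[No escape of mass]{No escape of mass for Hecke eigenforms on symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a symplectic group, or a non-split special orthogonal group, over a number field. We show that the $L^2$-mass of a cuspidal Hecke eigenform on $G$ decays exponentially in the cusps, uniformly in the form (see Theorem~\ref{t:main}). Hence arithmetic quantum limits on Siegel modular varieties of any degree, and on congruence quotients of $\SO(p,q)$ with $p-q\ge2$, are probability measures. No bound towards the Ramanujan conjecture is used.
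\end{abstract}
\maketitle

\section{Introduction.}

The quantum unique ergodicity conjecture of Rudnick and Sarnak~\cite{RS} predicts that the mass of an eigenfunction with large eigenvalue is nearly equidistributed. Lindenstrauss~\cite{Li} proved this for Hecke eigenfunctions on compact congruence surfaces. On the modular surface his theorem leaves open the possibility that part of the mass escapes into the cusp. Soundararajan~\cite{So} excluded this by an inequality for multiplicative functions, and Zaman~\cite{Za} extended the argument to Hilbert modular varieties. De Faveri and Shem-Tov~\cite{FS} then treated a congruence quotient of hyperbolic $4$-space, where the Fourier coefficients are no longer Hecke eigenvalues. In all these cases the group has rank one over its field of definition. Silberman and Venkatesh~\cite[Section 6.3]{SV2} list escape of mass as one of the obstacles to quantum unique ergodicity in higher rank.

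Two difficulties appear for larger groups. The first is geometric: the cusps overlap, and an inequality which holds in one cusp is spoiled when it is cut off near the others. The second is local. The Hecke relations among Fourier coefficients have an unbounded number of terms and involve Hecke operators of a Levi subgroup, whose norms can be large powers of the prime. One cannot appeal to the Ramanujan conjecture, which is false for these groups.

In this work we rule out escape of mass for all symplectic groups and all non-split orthogonal groups, of arbitrary rank. We use fundamental weights, as in the work of Mohammadi and Salehi Golsefidy~\cite{MS} on translates of closed horospherical orbits. They show that the behavior of such a translate is decided by the fundamental weights, rather than the roots. To count, they unfold to a parabolic quotient and divide the torus into regions according to the sizes of these weights. We average the mass of $|\phi|^2dx$ on translated horospheres against a small power of a fundamental weight, over the region where this weight dominates the others. The boundary of that region turns out to be negligible, which removes the first difficulty.\footnote{The normalization of the weights which makes the dominant subspace unique comes from Eskin, Margulis and Mozes~\cite{EMM}; see also~\cite{Gr}.}

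For the second difficulty we study a single Hecke operator, the sum over Kneser neighbors~\cite{Kn}. In the cusp it is the compression of a normal operator, and we show that the boundary terms are bounded independently of the prime. A commutator argument, suggested by Putnam's theory of hyponormal operators~\cite{Pu}, then shows that an eigenfunction cannot be concentrated at one height. We also use a linear recurrence of the kind introduced by Andrianov~\cite{An}. The idea of gaining a power from many primes at once is Soundararajan's, although we implement it differently.

\section{Statement of the results}\label{s:statement}

Let $F$ be a number field with ring of adeles $\bba$. Let $V$ be an $n$-dimensional $F$-vector space with a non-degenerate bilinear form such that $(x,y)=\vare(y,x)$. Put $G=\Sp(V)$ if $\vare=-1$ and $G=\SO(V)$ if $\vare=1$, and let $r$ be the Witt index of $V$. Throughout the paper we assume that
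\begin{equation}\label{e:standing}
n\ge 3\ \text{ and }\ n-2r\ge2\qquad\text{if }\vare=1.
\end{equation}
In other words, the orthogonal group is not split over $F$. Let $X=G(F)\backslash G(\bba)$.

Fix a basis of $V$. It gives a lattice $L_v\subseteq V_v$ at each finite place and the usual adelic norm $\|\cdot\|$ on each $\wedge^kV(\bba)$. Let $S$ be a finite set of places containing the infinite places, the dyadic places, and those where $L_v$ is not self-dual. For $v\notin S$ let $K_v$ be the stabilizer of $L_v$ in $G(F_v)$. By a \emph{Hecke cusp form} we mean a non-zero cuspidal automorphic form on $X$ which, for every $v\notin S$, is $K_v$-invariant and an eigenfunction of the Hecke algebra of $(G(F_v),K_v)$. Nothing is assumed about its level or its type at the places of $S$.

For a subspace $W\subseteq V$ of dimension $k$, choose $0\ne w\in\wedge^kW$ and put
\[
h_W(x)=-\log\|x^{-1}w\|,\qquad c_k=k(n-k)\qquad(x\in G(\bba)).
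\]
We measure depth in the cusps by
\[
\eta(x)=\max\Big(0,\ \max_{0\ne W\ne V}\frac{h_W(x)}{c_{\dim W}}\Big).
\]
By Mahler's criterion $\eta$ is a proper continuous function on $X$.

\begin{thm}\label{t:main}
There are $\sigma>0$, depending only on $n$, and $C>0$, depending only on $F$, $V$, its basis and $S$, such that every Hecke cusp form $\phi$ satisfies
\[
\int_Xe^{\sigma\eta(x)}|\phi(x)|^2dx\le C\int_X|\phi(x)|^2dx .
\]
\end{thm}

Since $\eta$ is proper, the following is immediate.

\begin{cor}\label{c:tight}
Let $\phi_i$ be $L^2$-normalized Hecke cusp forms. Then every weak* limit of the measures $|\phi_i|^2dx$ is a probability measure on $X$.
\end{cor}

This applies to Hecke--Maass forms, to their microlocal lifts~\cite{SV1}, and to holomorphic forms of growing weight. For $F=\mathbb Q$ it covers the Siegel modular varieties, the orthogonal Shimura varieties of dimension at least $4$, and the congruence hyperbolic manifolds of every dimension at least $3$ which come from rational quadratic forms.

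To see the role of the fundamental weights, let $G=\Sp_6$ over $\mathbb Q$, and let $x$ be the real diagonal matrix with entries $e^{\pm t_1},e^{\pm t_2},e^{\pm t_3}$, where $t_1\ge t_2\ge t_3\ge0$. Then
\[
\eta(x)=\max\Big(\frac{t_1}5,\ \frac{t_1+t_2}8,\ \frac{t_1+t_2+t_3}9\Big),
\]
and the three numerators are the fundamental weights. Consider the region where the $k$-th term is at least $(1-\theta)\eta$, for a small fixed $\theta$. There the $k$-th simple root is comparable to $\eta$, so only the $k$-th maximal parabolic subgroup is visible. On the boundary of the region the $k$-th term equals $(1-\theta)\eta$. So, once the mass is weighted by the exponential of that term, the boundary contributes only to a lower moment of $e^\eta$.

{\bf Siegel modular forms:} let $\mathcal F_g$ be the usual fundamental domain for $\Sp_{2g}(\mathbb Z)$ in the Siegel upper half space, and let $d\mu$ be the invariant measure.

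\begin{thm}\label{t:siegel}
There are $\sigma_g,C_g>0$ with the following property. Let $f$ be a holomorphic Siegel cusp form of degree $g$, level one and any weight $\kappa$, which is a Hecke eigenform of Petersson norm one. Then for all $t\ge1$,
\[
\int_{\{\tau\in\mathcal F_g:\ \det\operatorname{Im}\tau>t\}}|f(\tau)|^2(\det\operatorname{Im}\tau)^{\kappa}\,d\mu\le C_g\,t^{-\sigma_g}.
\]
\end{thm}

Let us say what is not proved here. We do not identify the limits in Corollary~\ref{c:tight}. Also, the proof does not cover the split orthogonal groups: Lemma~\ref{l:B} needs a hyperbolic plane in the Levi factor, and for these groups one of the maximal cusps has none.

\section{Preliminary and Notation}

\subsection{}
We have $h_0=h_V=0$ and $h_{\gamma W}(\gamma x)=h_W(x)$ for $\gamma\in G(F)$. The standard inequality $\|a\wedge b\wedge c\|\|a\|\le\|a\wedge b\|\|a\wedge c\|$ for decomposable vectors gives
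\begin{equation}\label{e:submod}
h_W+h_{W'}\le h_{W\cap W'}+h_{W+W'}.
\end{equation}
The form gives a $G$-equivariant $F$-isomorphism $\wedge^kV\to\wedge^{n-k}V$ which sends the line of $W$ to that of $W^\perp$. Hence $|h_W-h_{W^\perp}|\le C_0$ for a constant $C_0$. Put $\theta=n^{-2}$, and call $W$ \emph{dominant at $x$} if $h_W(x)>(1-\theta)c_{\dim W}\eta(x)$.

\begin{lem}\label{l:dominant}
\begin{itemize}
\item[i)] If two subspaces are dominant at $x$, then one contains the other.
\item[ii)] If $\theta\eta(x)>C_0$, there is an isotropic subspace $W\ne0$ such that $h_W(x)/c_{\dim W}\ge\eta(x)-C_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $W,W'$ have dimensions $k,k'$ and meet in dimension $i<\min(k,k')$. We have $c_i+c_{k+k'-i}=c_k+c_{k'}-2(k-i)(k'-i)$. So \eqref{e:submod} gives
\[
h_W+h_{W'}\le(c_k+c_{k'}-2)\eta\le(1-\theta)(c_k+c_{k'})\eta,
\]
which proves i). For ii), let $W$ attain the maximum which defines $\eta(x)$. Both $W$ and $W^\perp$ satisfy the inequality in ii), so both are dominant. By i) one of them is isotropic.
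\end{proof}

\subsection{}
For each $1\le k\le r$ fix a decomposition $V=W\oplus V'\oplus W^*$, where $W$ and $W^*$ are isotropic of dimension $k$ and $V'=(W\oplus W^*)^\perp$. We omit $k$ from the notation. Put $d=\dim V'$ and $\nu=d+k-\vare$. By Witt's theorem and \eqref{e:standing}, $G(F)$ is transitive on the isotropic subspaces of dimension $k$.

Let $P=MN$ be the stabilizer of $W$, where $M=\GL(W)\times G'$ and $G'$ is $\Sp(V')$ or $\SO(V')$. Its modular character is $\delta(p)=|\det p|_W|^\nu$, and
\[
h_W(px)=h_W(x)+\log|\det p|_W|\qquad(p\in P(\bba)).
\]
After enlarging $S$ we may assume that for $v\notin S$ and every $k$ the lattice $L_v$ decomposes accordingly, as $\La\oplus L'\oplus\La^*$.

Call $v\notin S$ \emph{good} if $V_v$ is split. By Chebotarev's theorem the number of good places with norm in $[y,2y]$ has order $y/\log y$. If $v$ is good and $\vare=1$, then $L'$ contains a unimodular hyperbolic plane, since $d\ge2$.

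\subsection{}\label{ss:local}
Let $v$ be good. Write $\ocal$, $\varpi$, $q$ for the ring of integers, a uniformizer and the norm of $v$, and put $L=L_v$. A bar denotes reduction modulo $\varpi$. Here $W$, $V'$ and all groups are taken over $F_v$.

For $x,y\in V$ let $x\cdot y$ be the endomorphism $u\mapsto(y,u)x-\vare(x,u)y$. The Lie algebra of $N$ is $W\cdot V'\oplus W\cdot W$. The second summand is central, and
\begin{equation}\label{e:bracket}
[w\cdot x,w'\cdot x']=-\vare(x,x')\,w\cdot w'\qquad(w,w'\in W,\ x,x'\in V').
\end{equation}
For a lattice $\La_1\subseteq W$ and an integral lattice $L_1'\subseteq V'$ put
\[
Z(\La_1)=\exp(\La_1\cdot\La_1),\qquad N(\La_1,L_1')=\exp(\La_1\cdot L_1'+\La_1\cdot\La_1).
\]
Thus $N(\ocal)=N(\La,L')$. Fix an additive character $\psi$ of $F_v$ with conductor $\ocal$. The characters of $Z(\La_1)$ are $\exp(w\cdot w')\mapsto\psi(\beta(w,w'))$, where $\beta$ is a bilinear form on $W$, alternating if $\vare=1$ and symmetric if $\vare=-1$. Such a character is trivial exactly when $\beta$ is integral on $\La_1$.

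A \emph{neighbor} of $L$ is a self-dual lattice $L_1$ with $[L:L\cap L_1]=q$. Its \emph{line} is the image $\ell$ of $\varpi L_1$ in $\bar L$, and $L\cap L_1$ is the preimage of $\ell^\perp$. Each isotropic line belongs to exactly one neighbor if $\vare=1$, and to exactly $q$ if $\vare=-1$. Every neighbor has the form $\gamma L$ with $\gamma\in G(F_v)$, so
\[
(T\phi)(x)=q^{-(n-1-\vare)/2}\sum_{\gamma L\text{ a neighbor of }L}\phi(x\gamma)
\]
is a Hecke operator.

\subsection{}
We will use two standard results. Put $D=2^nn!$, which bounds the order of the Weyl group.

\begin{thma}[See \cite{Bo,Ca}]
Let $v$ be good. In an irreducible admissible representation of $G(F_v)$ with a non-zero $K_v$-fixed vector, the space fixed by an Iwahori subgroup has dimension at most $D$.
\end{thma}

\begin{thmb}[See {\cite[I.2]{MW}}]
A cusp form $\phi$ is rapidly decreasing. In particular $\int_Xe^{s\eta}|\phi|^2dx<\infty$ for every $s$.
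\end{thmb}

\section{The neighbor operator in the cusp}\label{s:local}

We keep the notation of Section~\ref{ss:local}. In this section all constants depend only on $n$, and $q$ is assumed to be large in terms of $n$.

\subsection{}
Let $R$ be a unitary representation of $P(F_v)$ on a Hilbert space $\vcal$. Let $\kcal$ be the space of $M(\ocal)$-fixed vectors and $\Pi=\int_{N(\ocal)}R(u)du$. Then $\hcal=\Pi\kcal$ is the space of $P(\ocal)$-fixed vectors.

For $f\in\kcal$ put $f_{\La_1}=R(m)f$ if $m\in\GL(W)$ and $m\La=\La_1$, and put $f_{L_1'}=R(m)f$ if $m\in G'$ and $mL'=L_1'$. If $f\in\hcal$, these vectors are fixed by $N(\La_1,L')$ and $N(\La,L_1')$ respectively. Define operators on $\kcal$ by
\[
Af=q^{-(k-1)/2}\sum_{[\La:\La_1]=q}f_{\La_1},\qquad
T'f=q^{-(d-1-\vare)/2}\sum_{L_1'\text{ a neighbor of }L'}f_{L_1'} .
\]
The adjoint $A^*$ is the corresponding sum over the lattices $\La^+$ which contain $\La$ with index $q$; in particular $A^*$ preserves $\hcal$. The operators $A,A^*,T'$ commute, and $T'$ is self-adjoint. We have no useful bound for their norms.

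If $\vare=1$ put $T_0=0$. If $\vare=-1$ let $T_0=q^{-n/2}\sum_uR(u)$, acting on $\hcal$, where $u$ runs over the $q^k-1$ non-trivial classes modulo $Z(\La)$ of the elements $\exp(a\varpi^{-1}w\cdot w)$ with $a\in\ocal$, $w\in\La$. Then $\|T_0\|\le1$.

Let $z\in M$ act as $\varpi$ on $W$ and trivially on $V'$. For $\rho>0$ define operators on $\hcal$ by
\[
T(\rho)=\Pi(\rho A+T'+\rho^{-1}A^*)+T_0,\qquad U=\Pi R(z).
\]
Let $\Pi_i=R(z)^{-i}\Pi R(z)^i$ be the projection onto the vectors fixed by $N(\varpi^{-i}\La,L')$. These projections decrease with $i$. For $f\in\hcal$ we have $U^if=\Pi R(z)^if$, and so $\|U^if\|=\|\Pi_if\|$.

The same formulas make sense for functions on $P(F_v)$, with
\begin{equation}\label{e:R}
(R(p)f)(x)=\delta(p)^{-1/2}f(xp).
\end{equation}
Conjugation by the function $x\mapsto|\det x|_W|^t$ then changes $T(1)$ into $T(q^t)$ and $U$ into $q^{kt}U$.

\begin{lem}\label{l:formula}
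Let $\phi$ be a right $K_v$-invariant function on $G(F_v)$. Then $T\phi=T(1)\phi$ on $P(F_v)$.
\end{lem}

\begin{proof}
We sort the neighbors $L_1$ by the position of their line $\ell$.

Suppose $\ell\not\subseteq\bar\La^\perp$. Then $\La_1=L_1\cap W$ has index $q$ in $\La$, and fixing $\La_1$ amounts to fixing the image of $\ell$ in $\bar L/\bar\La^\perp$. This leaves $q^{d+k-1}$ isotropic lines if $\vare=1$, and $q^{d+k}$ lines if $\vare=-1$. In both cases there are $q^\nu$ neighbors. One of them is $mL$, where $m\in\GL(W)$ and $m\La=\La_1$. Its stabilizer in $N(\ocal)$ has index $\delta(m)^{-1}=q^\nu$. So these neighbors form one $N(\ocal)$-orbit, and they contribute $q^{\nu/2}\Pi R(m)\phi$ to the sum. Since $n-1-\vare-\nu=k-1$, this case gives $\Pi A\phi$.

Suppose $\ell\subseteq\bar\La^\perp$ and $\ell\not\subseteq\bar\La$. For each neighbor $L_1'$ of $L'$, the $N(\ocal)$-orbit of $\La\oplus L_1'\oplus\La^*$ consists of $q^k$ such neighbors. These orbits are distinct, since they induce different lattices in $W^\perp/W$. They exhaust this case, since a line of $\bar L'$ has $q^k$ lifts to $\bar\La^\perp$. This gives $\Pi T'\phi$.

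Finally, suppose $\ell$ is spanned by $\bar w$ with $w\in\La$. One neighbor is $mL$, where $m\in\GL(W)$ and $m\La=\La+\ocal\varpi^{-1}w$. It contributes $q^{\nu/2}R(m)\phi$, and these terms give $A^*\phi$. If $\vare=-1$, the other $q-1$ neighbors are $\exp(a\varpi^{-1}w\cdot w)L$ with $a$ a unit. They give $T_0\phi$.
\end{proof}

\subsection{}
Although $A$ and $T'$ may be large, they move only a bounded part of a vector out of $\hcal$. Put
\[
B=(1-\Pi)A\Pi=A\Pi-\Pi A .
\]
The second equality holds because $A^*$ preserves $\hcal$.

\begin{lem}\label{l:B}
We have $\|B\|\le2$, and $\|Bf\|\gg\|(\Pi-\Pi_1)f\|$ for all $f\in\kcal$.
\end{lem}

\begin{proof}
We may assume $f\in\hcal$. Put $g_{\La_1}=(1-\Pi)f_{\La_1}$. This vector is fixed by $N(\La_1,L')$, and $Bf=q^{-(k-1)/2}\sum g_{\La_1}$. We decompose $\vcal$ according to the characters $\beta$ of $Z(\La)$ and estimate $\|\sum g_{\La_1}\|^2$ in each component. The $\beta$-component of $g_{\La_1}$ vanishes unless $\beta$ is integral on $\La_1$.

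If $\beta$ is integral on $\La$, then $N(\ocal)$ acts through an abelian group. For $\La_1\ne\La_2$ we have $\La_1+\La_2=\La$. So the product of the projections onto the vectors fixed by $N(\La_1,L')$ and by $N(\La_2,L')$ is $\Pi$. Hence the $g_{\La_1}$ are pairwise orthogonal.

Call $\beta$ \emph{exceptional for $\La$} if it is not integral on $\La$ but is integral on two different sublattices of index $q$. If $\beta$ is neither integral nor exceptional, at most one $g_{\La_1}$ is non-zero. If $\beta$ is exceptional, then $\varpi\beta$ is integral on $\La$. Its reduction $\bar\beta$ is non-zero and vanishes on two hyperplanes of $\bar\La$. Their intersection lies in the radical, so $\bar\beta$ has rank two. Let $\pfr$ be the quotient of $\bar\La$ by the radical.

If $\vare=-1$, the form $\bar\beta$ vanishes on exactly two hyperplanes, so $\|\sum g_{\La_1}\|^2\le2\sum\|g_{\La_1}\|^2$.

If $\vare=1$, it vanishes on $q+1$ hyperplanes, one for each line $a\subseteq\pfr$; write $g_a$ for the corresponding vectors. Lift $\pfr$ to a rank two summand $\La_0$ of $\La$, and let $x,x'\in L'$ be isotropic with $(x,x')=1$. Work in the space of vectors fixed by $\exp(\varpi w\cdot x)$ and $\exp(\varpi w\cdot x')$ for all $w\in\La_0$, which contains every $g_a$. There the elements $\exp(w\cdot x)$ and $\exp(w\cdot x')$ give two actions of $\pfr$, whose commutator pairing is perfect by \eqref{e:bracket}. By the Stone--von Neumann theorem this space is $\ell^2(\pfr)\otimes\mathcal U$, with the first action by translations and the second by characters. The vector $g_a$ is fixed by both actions of $a$, and $a^\perp=a$. Hence $g_a=q^{-1/2}\mathbf 1_a\otimes u_a$ for some $u_a\in\mathcal U$, and
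\[
\Big\|\sum_ag_a\Big\|^2=\Big(1-\frac1q\Big)\sum_a\|u_a\|^2+\frac1q\Big\|\sum_au_a\Big\|^2 .
\]
This lies between $\frac12\sum\|g_a\|^2$ and $2\sum\|g_a\|^2$.

There are between $q^{k-1}$ and $2q^{k-1}$ lattices $\La_1$, so we get $\|Bf\|^2\le4\|f\|^2$.

For the lower bound let $e_\La=1$ if $\vare=1$. If $\vare=-1$, let $e_\La$ be the projection onto the components which are not exceptional for $\La$. We have shown that
\[
\|Bf\|^2\ge\tfrac12q^{1-k}\sum_{\La_1}\|e_\La(1-\Pi)f_{\La_1}\|^2 .
\]
Let $\La^+\supseteq\La$ have index $q$, and let $\Pi_{\La^+}$ be the projection onto the vectors fixed by $N(\La^+,L')$. Some element of $\GL(W)$ carries the pair $(\La,\La_1)$ to $(\La^+,\La)$. Therefore
\begin{equation}\label{e:lower}
\|Bf\|^2\ge\tfrac12\|e_{\La^+}(1-\Pi_{\La^+})f\|^2\ge\tfrac12\|(1-\Pi_{\La^+})f\|^2-\tfrac12\|(1-e_{\La^+})f\|^2,
\end{equation}
and none of these norms depends on $\La^+$.

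Every element of $N(\varpi^{-1}\La,L')$ is a product of $O(1)$ elements of the various groups $N(\La^+,L')$. This is clear modulo $Z(\varpi^{-1}\La)$. For $Z(\varpi^{-1}\La)$ itself, use commutators if $\vare=1$, and the fact that the squares $w\cdot w$ span $\La\cdot\La$ if $\vare=-1$. Hence
\[
\|(1-\Pi_1)f\|\le\sup_{u\in N(\varpi^{-1}\La,L')}\|R(u)f-f\|\ll\|(1-\Pi_{\La^+})f\|.
\]
This finishes the proof if $\vare=1$.

Let $\vare=-1$, and let $\beta$ be integral on $\La$ and exceptional for $\La^+=\La+\ocal\varpi^{-1}w$. Then $\beta(w,w)\in\varpi\ocal$. Also $\beta$ is non-zero modulo $\varpi$ on $\La$, since otherwise the reduction of $\varpi\beta$ on $\La^+$ would have rank at most one. A non-zero quadratic form on $\bar\La$ vanishes on a proportion at most $2/q$ of the lines, and the components with $\beta\not\equiv0\pmod\varpi$ are killed by $\Pi_1$. Averaging over $\La^+$ we get $\|(1-e_{\La^+})f\|^2\le\frac2q\|(1-\Pi_1)f\|^2$. As $q$ is large, the lemma follows from \eqref{e:lower}.
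\end{proof}

\begin{lem}\label{l:Tprime}
We have $\|(1-\Pi)T'\Pi\|\ll1$.
\end{lem}

\begin{proof}
Let $f\in\hcal$, and let $L_1',L_2'$ be neighbors of $L'$ with different lines. The groups $N(\La,L'\cap L_i')$, $i=1,2$, are normal in $N(\ocal)$ and generate it. The $i$-th of them fixes $(1-\Pi)f_{L_i'}$. So these two vectors are orthogonal. If $\vare=1$ there are $O(q^{d-2})$ isotropic lines, each with one neighbor, and we are done.

If $\vare=-1$ there are $O(q^{d-1})$ lines. So it suffices to show that
\begin{equation}\label{e:frame}
\Big\|(1-\Pi)\sum_af_{L'_a}\Big\|^2\le2q\|f\|^2,
\end{equation}
where $L'_a$ runs over the $q$ neighbors with a given line. These meet $L'$ in the same lattice $L_0$. Together with $L'$ they correspond to the $q+1$ lines $a$ of the plane $\pfr=L_0^\vee/L_0$, where $L_0^\vee$ is the dual lattice. We decompose according to the characters $\beta$ of $Z(\varpi^{-1}\La)$. Only those which are integral on $\La$ occur in the vectors $f_{L'_a}$.

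Suppose $\beta\equiv0\pmod\varpi$ on $\La$. By \eqref{e:bracket} the actions of the groups $N(\La,L'_a)$ and $N(\ocal)$ commute. A vector fixed by two of the groups $N(\La,L'_a)$ is fixed by $N(\ocal)$, since $L'_a+L'_{a'}\supseteq L'$. So the vectors $(1-\Pi)f_{L'_a}$ are orthogonal.

Otherwise choose $w\in\La$ such that $\beta(w,w)$ is a unit. On the vectors fixed by $\exp(w\cdot L_0)$, the operators $\varrho(x)=R(\exp(w\cdot x))$ are defined for $x\in\pfr$. They satisfy
\[
\varrho(x)\varrho(x')=\psi\big(\tfrac12\beta(w,w)(x,x')\big)\varrho(x+x'),
\]
and the pairing on the right is perfect. The projection $Q_a=q^{-1}\sum_{x\in a}\varrho(x)$ fixes $f_{L'_a}$. Summing over all $q+1$ lines,
\[
\sum_aQ_a=1+q^{-1}\sum_{x\in\pfr}\varrho(x).
\]
The last term has square $1$, by orthogonality of characters. Hence $\sum Q_a\le2$, and so $\|\sum f_{L'_a}\|^2\le2\sum\|f_{L'_a}\|^2$ in this component. This proves \eqref{e:frame}.
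\end{proof}

\subsection{}
We next show that a vector which is nearly killed by $A$ has to be spread over many of the levels $\Pi_i-\Pi_{i+1}$.

\begin{lem}\label{l:spread}
For $g\in\kcal$ we have $\|(1-\Pi_D)g\|\ll\|(1-\Pi)g\|+\|Ag\|$.
\end{lem}

\begin{proof}
We have $Bg=A\Pi g-\Pi Ag$ and $A^*\Pi g=\Pi A^*g-B^*g$. Since $A$ is normal,
\[
\|Bg\|\le\|A^*\Pi g\|+\|Ag\|\le\|B^*g\|+2\|Ag\|.
\]
Now $B^*=B^*(1-\Pi)$, so Lemma~\ref{l:B} gives $\|(\Pi-\Pi_1)g\|\ll\|(1-\Pi)g\|+\|Ag\|$. Apply this to $R(z)^ig$, noting that $R(z)$ is unitary and commutes with $A$. We get
\[
\|(1-\Pi_{i+1})g\|\ll\|(1-\Pi_i)g\|+\|Ag\|,
\]
and the lemma follows by induction.
\end{proof}

By \emph{local data} we mean a number $\lambda\in\mathbb C$, a polynomial $\Phi$ of degree at most $D$ whose largest coefficient has absolute value $1$, and numbers $\rho_0,\dots,\rho_D\in[1,\bar\rho]$ which are pairwise at least $\tau$ apart, where $0<\tau\le1$. For $f\in\hcal$ put
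\[
\mathcal E_j(f)=\|(T(\rho_j)-\lambda)f\|+\|\Phi(\rho_j^kU)f\| .
\]
The following is the main local result. No bound on $\lambda$ or on the roots of $\Phi$ is needed.

\begin{prop}\label{p:local}
There is $C_1=C_1(n)\ge1$ such that, with $\Xi=C_1(\bar\rho/\tau)^{C_1}$, all $f,f_0,\dots,f_D\in\hcal$ satisfy
\[
\|f\|\le\Xi\sum_{j=0}^D\big(\|f-f_j\|+\mathcal E_j(f_j)\big).
\]
\end{prop}

\begin{proof}
Let $\xi$ be the sum on the right. We write $O^*(\xi)$ for a quantity of norm at most $(\bar\rho/\tau)^{O(1)}O(\xi)$. By Lagrange interpolation, if a vector-valued polynomial of degree $m\le D$ is $O^*(\xi)$ at $m+1$ of the points $\rho_j$, or of the points $\rho_j^k$, then all its coefficients are $O^*(\xi)$.

Since $\|U\|\le1$, we have $\Phi(\rho_j^kU)f=O^*(\xi)$ for all $j$. Looking at the largest coefficient of $\Phi$ we get $U^if=O^*(\xi)$ for some $i\le D$. Hence
\begin{equation}\label{e:shallow}
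\Pi_Df=O^*(\xi).
\end{equation}

Put $B'=(1-\Pi)T'\Pi-T_0\Pi$, so that $\|B'\|\ll1$ by Lemma~\ref{l:Tprime}. On $\hcal$ we have
\[
T(\rho)-\lambda=\rho(A-B)+(T'-\lambda-B')+\rho^{-1}A^* .
\]
Let $b\ge1$ be a constant to be chosen, and put $Y=b+|A|+|T'-\lambda|$. This operator on $\kcal$ commutes with $A$, $A^*$ and $T'$. After multiplication on the left by $Y^{-1}$, each of the three coefficients above has norm $O(1)$. We may therefore replace $f_j$ by $f$, and we obtain $Y^{-1}(T(\rho_j)-\lambda)f=O^*(\xi)$. Multiplying by $\rho_j$ and interpolating,
\[
Y^{-1}A^*f=O^*(\xi),\qquad Y^{-1}(T'-\lambda)f=Y^{-1}B'f+O^*(\xi).
\]
Put $g=bY^{-1}f$. Then $f-g=Y^{-1}(|A|+|T'-\lambda|)f$. As the operators involved are normal and commute,
\[
\|f-g\|\le b^{-1}\|B'\|\,\|f\|+O^*(\xi),\qquad\|Ag\|=b\,O^*(\xi).
\]
Also $\|(1-\Pi)g\|\le\|f-g\|$. So Lemma~\ref{l:spread} and \eqref{e:shallow} give
\[
\|f\|\le\|\Pi_Df\|+\|f-g\|+\|(1-\Pi_D)g\|\ll b^{-1}\|f\|+b\,O^*(\xi).
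\]
It remains to take $b$ large in terms of $n$.
\end{proof}

\subsection{}
The loss $\Xi$ can be recovered by using many places. Let $\pcal$ be a finite set of good places of large norm. Let $\vcal$ be a unitary representation of $\prod_{v\in\pcal}P(F_v)$, and let $\hcal$ now be the space of vectors fixed by every $P(\ocal_v)$. Suppose local data are given at each $v\in\pcal$, with the same $\bar\rho$ and $\tau$.

\begin{prop}\label{p:many}
Suppose $|\pcal|\ge4(D+1)^2\Xi^2$. Let $f_0,\dots,f_D\in\hcal$ satisfy $\mathcal E_{v,j}(f_j)\le\xi$ for all $v$ and $j$. Then
\[
\|f_0\|\ll\max_j\|f_j-f_0\|+|\pcal|\,\Xi\,\xi .
\]
\end{prop}

\begin{proof}
Let $\Theta$ and $\Theta'$ be the two operators on $\hcal$ which occur in $\mathcal E_{v,j}$. Put $\kappa=(4(D+1)\Xi)^{-1}$, and let $E_{v,j}$ be the spectral projection of $\Theta^*\Theta+\Theta'^*\Theta'$ for the interval $(\kappa^2,\infty)$. Projections attached to different places commute, because they come from commuting groups.

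Let $f\in\hcal$. Apply Proposition~\ref{p:local} at $v$ to $f$ and the vectors $(1-E_{v,j})f$. We get $\|f\|\le\Xi\sum_j\|E_{v,j}f\|+\frac12\|f\|$. By the Cauchy--Schwarz inequality,
\[
\frac1{D+1}\sum_jE_{v,j}\ge\gamma,\qquad\text{where }\gamma=\frac1{4(D+1)^2\Xi^2}.
\]
For a map $J:\pcal\to\{0,\dots,D\}$ put $Q_J=\prod_v(1-E_{v,J(v)})$. The average of $Q_J$ over all $J$ is a product of commuting positive operators, each at most $1-\gamma$. So it is at most $(1-\gamma)^{|\pcal|}\le\frac12$. Hence $\|(1-Q_J)f_0\|^2\ge\frac12\|f_0\|^2$ for some $J$.

For this $J$ put $\Gamma_j=1-\prod_{J(v)=j}(1-E_{v,j})$. These are commuting projections, and $1-Q_J\le\sum_j\Gamma_j$. Since $\|E_{v,j}f_j\|\le\xi/\kappa$, we have
\[
\|\Gamma_jf_0\|\le\|f_0-f_j\|+|\pcal|\,\xi/\kappa .
\]
The proposition follows.
\end{proof}

\section{The mass of translated horospheres}

In this section Theorem~\ref{t:main} is proved. Let $\phi$ be a Hecke cusp form of norm one, and put
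\[
I(s)=\int_Xe^{s\eta}|\phi|^2dx\qquad(s\ge0).
\]
This function is increasing, and it is finite by Theorem B. By H\"older's inequality,
\begin{equation}\label{e:holder}
I((1-\theta)s)\le I(s)^{1-\theta}.
\end{equation}
Implied constants may now depend on $F$, $V$, its basis and $S$, but never on $\phi$. The letter $C$ denotes exponents which depend only on $n$.

\subsection{}
Fix $1\le k\le r$, and let $\ycal=P(F)\backslash G(\bba)$, with the measure lifted from $X$. Define functions on $\ycal$ by
\[
h=h_W/c_k,\qquad\omega=h-(1-\theta)\eta .
\]
Thus $\omega>0$ exactly where $W$ is dominant, and there $0<h\le\eta$. By Lemma~\ref{l:dominant}\,i), the set $\{\omega>0\}$ maps injectively to $X$.

Let $y$ be large, and let $\pcal$ be the set of good places with norm in $[y,2y]$. Put
\[
t_0=2nD\log(2y),\qquad f_s=\mathbf 1_{\{\omega>t_0\}}\,e^{sh/2}\phi\in L^2(\ycal).
\]
The function $h$ is constant on each right translate of the closed orbit of $\{p\in P(\bba):|\det p|_W|=1\}$. So $\|f_s\|^2$ is a weighted average of the mass of $\phi$ on translated horospherical orbits, as in~\cite[Section 6]{MS}.

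Let $\vcal$ be the $L^2$-space of
\[
P(F)\backslash\Big(\prod_{v\in\pcal}P(F_v)\times G(\bba^\pcal)\Big),
\]
where $\bba^\pcal$ denotes the adeles away from $\pcal$ and we use left Haar measure on each $P(F_v)$. Formula \eqref{e:R} makes $\vcal$ a unitary representation of $\prod_{v\in\pcal}P(F_v)$. By the Iwasawa decomposition, restriction identifies the $\prod_{v\in\pcal}K_v$-fixed vectors of $L^2(\ycal)$ isometrically with $\hcal$. In this way $f_s\in\hcal$.

Let $\lambda_v$ be the eigenvalue of $T$ on $\phi$ at $v$. By Lemma~\ref{l:formula} we have, pointwise on the space above,
\begin{equation}\label{e:exact1}
(T_v(1)-\lambda_v)\phi=0 .
\end{equation}

We need a second relation. The matrix coefficient of $\phi$ on $G(F_v)$ is a zonal spherical function, so $\phi$ generates an irreducible representation of $G(F_v)$. The functions
\[
x\mapsto\int_{N(\ocal_v)}\phi(xuz^i)\,du\qquad(0\le i\le D)
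\]
lie in this representation. By the Iwahori factorization they are fixed by the preimage in $K_v$ of the reduction of $P$, which contains an Iwahori subgroup. By Theorem A they are linearly dependent. So there is a polynomial $\Phi_v$ of degree at most $D$, whose largest coefficient has absolute value $1$, such that
\begin{equation}\label{e:exact2}
\Phi_v(U_v)\phi=0 .
\end{equation}

\begin{lem}\label{l:cutoff}
Let $0\le s\le1$.
\begin{itemize}
\item[i)] We have $I(s)\ll y^C+\max_k\|f_s\|^2$.
\item[ii)] For $v\in\pcal$ and $\rho=q_v^{s/2c_k}$ we have
\[
\|(T_v(\rho)-\lambda_v)f_s\|+\|\Phi_v(\rho^kU_v)f_s\|\ll y^CI(s)^{(1-\theta)/2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
The set where $\theta\eta\le C_0+t_0$ contributes $O(y^C)$ to $I(s)$. By Lemma~\ref{l:dominant}\,ii), every other point of $X$ lifts, for some $k$, to a point of $\ycal$ with $h\ge\eta-C_0$. At that point $\omega>t_0$. This proves i).

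For ii), write either operator in \eqref{e:exact1} or \eqref{e:exact2} as $\Theta=\int R(p)\,d\mathfrak m(p)$. Here $\mathfrak m$ is a complex measure on $P(F_v)$ of total variation $O(y^C)$, supported on elements $p$ such that $p$ and $p^{-1}$ have operator norm at most $q_v^D$. Right translation by such a $p$ changes $\omega$ by at most $t_0$.

Let $\chi=\mathbf 1_{\{\omega>t_0\}}$. The vector to be estimated is $e^{sh/2}\Theta(\chi\phi)$. Since $\Theta\phi=0$,
\[
\Theta(\chi\phi)(x)=\int\big(\chi(xp)-\chi(x)\big)(R(p)\phi)(x)\,d\mathfrak m(p).
\]
The integrand vanishes unless $xp$ lies in $\Sigma=\{0<\omega\le2t_0\}$. As $R$ is unitary, the norm in question is $O(y^C\|\mathbf 1_\Sigma\,e^{sh/2}\phi\|)$. The set $\Sigma$ maps injectively to $X$, and on it $h\le(1-\theta)\eta+2t_0$. Hence
\[
\|\mathbf 1_\Sigma\,e^{sh/2}\phi\|^2\le e^{2t_0}I((1-\theta)s),
\]
and ii) follows from \eqref{e:holder}.
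\end{proof}

\subsection{}
We now show that once $I(s)$ is large, it has to grow very quickly. Put $s_0=1/(8C_1)$.

\begin{prop}\label{p:growth}
There are $a'>0$ and $I_0\ge1$, independent of $\phi$, with the following property. If $I(s)\ge I_0$ and $s'=s+I(s)^{-a'}\le s_0$, then $I(s')>2I(s)$.
\end{prop}

\begin{proof}
Let $a>0$ be small in terms of $n$, and put $a'=as_0/2$. Suppose that $I=I(s)$ is large and that $I(s')\le2I$. Put
\[
y=I^a,\qquad\tau=y^{-s_0},\qquad s_j=s+j\tau\quad(1\le j\le D),
\]
and let the index $j=0$ refer to $s$ itself. Then $s'=s+\tau^{1/2}$, so every $s_j$ is at most $s'$. Since $a$ is small, Lemma~\ref{l:cutoff}\,i) gives a $k$ for which
\begin{equation}\label{e:big}
\|f_s\|^2\gg I .
\end{equation}

We have $e^{tu}-1\le te^u$ for $0\le t\le1$ and $u\ge0$. Take $t=j\tau^{1/2}$ and $u=\tau^{1/2}h/2$. This gives
\begin{equation}\label{e:close}
\|f_{s+j\tau}-f_s\|^2\le D^2\tau\,I(s')\ll\tau I .
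\end{equation}

At $v\in\pcal$ take the local data $\lambda_v$, $\Phi_v$ and $\rho_j=q_v^{(s+j\tau)/2c_k}$. These numbers lie in $[1,\bar\rho]$ with $\bar\rho=(2y)^{s_0}$, and they are at least $\tau$ apart because $y$ is large. So $\Xi\ll y^{2s_0C_1}=y^{1/4}$. On the other hand $y/\log y\ll|\pcal|\ll y$. Thus Proposition~\ref{p:many} applies to the vectors $f_{s+j\tau}$. Together with \eqref{e:close} and Lemma~\ref{l:cutoff}\,ii) it gives
\[
\|f_s\|\ll I^{1/2}\big(\tau^{1/2}+y^CI^{-\theta/2}\big).
\]
If $aC<\theta/2$, the expression in parentheses tends to $0$ as $I\to\infty$. This contradicts \eqref{e:big} when $I$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We use the iteration from Borel's growth lemma. Put $\sigma=s_0/2$. Increase $I_0$ so that $\sum_{i\ge0}(2^iI_0)^{-a'}\le\sigma$, and suppose that $I(\sigma)\ge I_0$. Define
\[
\sigma_0=\sigma,\qquad\sigma_{i+1}=\sigma_i+I(\sigma_i)^{-a'}.
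\]
By Proposition~\ref{p:growth} and induction, $\sigma_i\le s_0$ and $I(\sigma_i)\ge2^iI_0$ for all $i$. Hence $I(s_0)=\infty$, contrary to Theorem B. Therefore $I(\sigma)<I_0$.
\end{proof}

\section{Siegel modular forms.}

\begin{proof}[Proof of Theorem~\ref{t:siegel}]
Let $F=\mathbb Q$ and $G=\Sp_{2g}$, with the standard symplectic basis and $S=\{\infty,2\}$. By strong approximation $X/\prod_pG(\mathbb Z_p)=\Sp_{2g}(\mathbb Z)\backslash\Sp_{2g}(\mathbb R)$. The form $f$ lifts to a Hecke cusp form $\phi$ such that, for $x\in\Sp_{2g}(\mathbb R)$ and $\tau=x\cdot i1_g$,
\[
|\phi(x)|^2=|f(\tau)|^2(\det\operatorname{Im}\tau)^\kappa .
\]
Let $W$ be the Lagrangian subspace spanned by the first $g$ basis vectors. By the Iwasawa decomposition $h_W(x)=\frac12\log\det\operatorname{Im}\tau$. Since $c_g=g^2$, we get
\[
e^{\eta(x)}\ge(\det\operatorname{Im}\tau)^{1/2g^2}.
\]
The claim now follows from Theorem~\ref{t:main} and Markov's inequality, with $\sigma_g=\sigma/2g^2$.
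\end{proof}

\end{document}
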